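\documentclass[10pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Ro}{\mathring{R}}
\newcommand{\scp}[1]{\langle #1\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title[Simply connected negative Einstein five-manifolds]{Extensions of Ricci solitons and simply connected Einstein five-manifolds with negative scalar curvature}
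\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many closed simply connected five-manifolds that carry Einstein metrics of negative scalar curvature. The symmetric space $\SL_3(\R)/\SO(3)$ is the Einstein one-dimensional extension of a homogeneous Ricci soliton, and it has finite volume quotients all of whose ends are modeled on this extension. We deform the extension to an explicit Einstein metric on a plane bundle, use it to close the ends, and perturb the result to an Einstein metric. It follows that closed simply connected Einstein manifolds with negative scalar curvature exist in every dimension $n\geq4$, with the possible exception of $n=7$.
\end{abstract}

\maketitle

\section{Introduction}

A Riemannian metric $g$ is \emph{Einstein} when $\Ric=\lambda g$ for a constant $\lambda$. This paper concerns closed manifolds with $\lambda<0$, for which there are few constructions. Besides locally symmetric spaces, one has the K\"ahler--Einstein metrics of Aubin and Yau \cite{Au,Ya}, the Dehn fillings of real hyperbolic manifolds of Anderson and Bamler \cite{An,Ba1}, and the metrics on Gromov--Thurston manifolds of Fine--Premoselli and Hamenst\"adt--J\"ackel \cite{FP,HJ2}. Of these, only the K\"ahler construction yields simply connected manifolds, and it is confined to even dimensions. To our knowledge no closed simply connected example of odd dimension has been found.

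Non-compact examples are plentiful. He, Petersen and Wylie \cite{HPW}, generalizing work of Lauret \cite{La}, showed that every non-flat, non-trivial normal semi-algebraic Ricci soliton has an Einstein one-dimensional extension. The limits of such constructions are now understood. B\"ohm and Lafuente \cite{BL} proved the Alekseevskii conjecture and deduced that closed locally homogeneous Einstein manifolds with $\lambda<0$ are locally symmetric. Martinez Wagner \cite{MW} proved that an Einstein manifold with $\lambda<0$ and a proper cocompact isometric action of a connected group is the product of a homogeneous space and a compact manifold. So symmetry by itself gives no new closed examples. We use a one-dimensional extension in a different way, as the model for a cusp that is then closed up.

\begin{thm}\label{thm:main}
Infinitely many pairwise non-homeomorphic closed simply connected five-manifolds admit Einstein metrics with negative scalar curvature.
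\end{thm}

In dimensions two and three Einstein metrics have constant curvature, so no simply connected closed example exists. Taking products with K\"ahler--Einstein manifolds settles all other dimensions but one.

\begin{cor}\label{cor:dim}
For every $n\geq4$ with $n\neq7$ there is a closed simply connected Einstein $n$-manifold with negative scalar curvature.
\end{cor}

\begin{rem}
Every closed simply connected five-manifold has a metric of positive scalar curvature \cite{GL}. Hence in dimension five a negative Einstein metric does not obstruct positive scalar curvature, and need not realize the Yamabe invariant.
\end{rem}

The manifolds are easy to describe. Let $\X=\SL_3(\R)/\SO(3)$, with the symmetric metric $g_0$ for which $\Ric=-g_0$. We fix an arithmetic lattice $\Gamma$ of $\Q$-rank one in $\SL_3(\R)$. The cross-section of each cusp of $\Gamma\backslash\X$ is a circle bundle over a three-dimensional solvmanifold. For a prime $p$, let $\Lambda_p\subset\Gamma$ be generated by all conjugates of the $p$-th powers of these circles. Since $\X$ has rank two, the normal subgroup theorem of Margulis shows that $\Lambda_p$ has finite index. Filling the circles in the cusps of $\Lambda_p\backslash\X$ with discs then gives a closed simply connected manifold $M_p$. Theorem \ref{thm:main} follows from the next result.

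\begin{thm}\label{thm:precise}
For every sufficiently large prime $p$, the closed simply connected five-manifold $M_p$ has a metric $g_p$ with $\Ric=-g_p$. Moreover:
\begin{enumerate}
\item The holonomy group of $g_p$ is $\SO(5)$.
\item The sectional curvature of $g_p$ is bounded independently of $p$.
\item $b_2(M_p)\to\infty$ as $p\to\infty$.
\item Given $R,\varepsilon>0$, consider the points of $M_p$ that are the center of an embedded copy of the $R$-ball of $\X$ on which $g_p$ is $\varepsilon$-close to $g_0$ in $C^2$. The proportion of the volume of $M_p$ occupied by these points tends to $1$.
\end{enumerate}
\end{thm}

\begin{rem}
The gluing scheme is that of Einstein Dehn filling \cite{An,Ba1}, and cusps of rank one symmetric spaces were closed, without the Einstein condition, in \cite{HS}. Our model metric is built from Calabi's K\"ahler--Einstein metric on a line bundle over a torus \cite{Ca}, which Biquard and Guenancia \cite{BG} used to study cone metrics on compactified ball quotients. We add to it a fifth direction that acts by automorphisms, as in Heber's rank one reduction \cite{He}. Other cohomogeneity one deformations of Einstein extensions appear in \cite{Th}. The use of invariant tensors on a cusp follows \cite{Ba1,Ba2}, and the passage from $L^2$ to uniform estimates follows \cite{HJ1,HJ2}.
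\end{rem}

\begin{rem}
In rank one the fillings are close to negatively curved, and Koiso's Bochner formula \cite{Ko} controls the linearized equation. Here the model has planes of positive curvature and that formula fails near the filled circles. The main new estimate is Proposition \ref{prop:modelgap}, which replaces it.
\end{rem}

\begin{rem}
We do not settle dimension seven, and we do not determine the diffeomorphism type of $M_p$.
\end{rem}

Section 2 describes $\X$ as a one-dimensional extension, introduces the lattice, and recalls the linearized Einstein operator. Section 3 constructs the model metric, and section 4 proves that the operator is positive on it. In section 5 we define $M_p$, study its topology, and give it an approximately Einstein metric. Section 6 solves the Einstein equation and proves the results stated above.

\section{Preliminaries}

We first fix coordinates on the symmetric space, then describe the cusps of the lattice, and finally collect some formulas for symmetric tensors.

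\subsection{The symmetric space as a one-dimensional extension}
At the base point $o\in\X$ the metric $g_0$ gives $v\in\mathfrak{sl}_3(\R)$ the squared length $3\tr\big(\frac12(v+v^t)\big)^2$. Let $X,Y,Z$ be the matrix units in positions $(1,2)$, $(2,3)$, $(1,3)$, and let $U=\frac13\diag(1,-2,1)$. The nonzero brackets are
\[
[U,X]=X,\qquad [U,Y]=-Y,\qquad [X,Y]=Z.
\]
These matrices span the Lie algebra of the unimodular group $H$ of upper triangular matrices with diagonal $(d,d^{-2},d)$, $d>0$. Its nilradical $N$ is the Heisenberg group, and its center is $C=\exp(\R Z)$. We regard $U,X,Y,Z$ as left invariant fields on $H$, with dual coframe $\theta_U,\theta_X,\theta_Y,\theta_Z$.

For a positive function $\varphi(\tau)$ define
\begin{equation}\label{eq:ansatz}
g_\varphi=\frac{d\tau^2}{\varphi}+2\theta_U^2+\tau(\theta_X^2+\theta_Y^2)+\varphi\,\theta_Z^2 .
\end{equation}
The map $(\tau,\eta)\mapsto\eta\cdot\diag(e^s,1,e^{-s})\cdot o$, where $\tau=\frac32e^{-2s}$, identifies $(0,\infty)\times H$ with $\X$. Along $\partial_s,U,X,Y,Z$ the metric $g_0$ is diagonal, with entries $6$, $2$, $\frac32e^{-2s}$, $\frac32e^{-2s}$, $\frac32e^{-4s}$. Thus
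\[
g_0=g_\varphi\quad\text{with}\quad\varphi=\tfrac23\tau^2 .
\]
The level sets of $\tau$ are horospheres. Each is an algebraic Ricci soliton with $\Ric=-I+D$, where $D=\diag(0,\frac23,\frac23,\frac43)$, and $\X$ is its Einstein extension in the sense of \cite[Theorem 1.1]{HPW}.

\subsection{A lattice and its cusps}
Let $K=\Q(\sqrt2)$, with Galois conjugation $x\mapsto\bar x$, and let $F$ be the $3\times3$ matrix with ones on the antidiagonal and zeros elsewhere. Set
\[
\Gamma=\{\gamma\in\SL_3(\Z[\sqrt2]):\ \bar\gamma^tF\gamma=F,\ \ \gamma\equiv I \bmod 4\}.
\]
This is an arithmetic lattice of $\Q$-rank one in $\SL_3(\R)$, see \cite[Section 6.6]{Mo}. Every eigenvalue $d$ of an element of $\Gamma$ is a unit for which $(d-1)/4$ is an algebraic integer. If $d$ is a root of unity then all conjugates of $(d-1)/4$ have modulus less than one, so $d=1$. Hence $\Gamma$ is torsion free.

\begin{prop}\label{prop:cusps}
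There is a family of pairwise disjoint open horoballs $B_P\subset\X$, permuted by $\Gamma$ with finitely many orbits, such that $\Gamma$ acts cocompactly on the complement of their union. There is $\tau_1>0$ such that for each $P$, after a conjugation in $\SL_3(\R)$, we have $B_P=\{\tau<\tau_1\}$, the stabilizer $\Gamma_P$ of $B_P$ is a cocompact lattice in $H$, and $\Gamma_P\cap N$ is a cocompact lattice in $N$.
\end{prop}

\begin{proof}
The index $P$ runs over the proper rational parabolic subgroups. Each is conjugate in $\SL_3(K)$ to the upper triangular group, whose $\Q$-split torus is $\{\diag(t,1,t^{-1})\}$. Reduction theory in $\Q$-rank one \cite[Section III.2]{BJ} gives the proposition with $H$ replaced by the group of upper triangular matrices whose diagonal $(d_1,d_2,d_3)$ has $|d_1|=|d_3|$. It remains to see that $d_i>0$ on $\Gamma_P$. The $d_i$ are units of $\Z[\sqrt2]$ congruent to $1$ modulo $4$. The units are $\pm(1+\sqrt2)^k$, and modulo $4$ the powers of $1+\sqrt2$ are $1$, $1+\sqrt2$, $3+2\sqrt2$ and $3+\sqrt2$. None of these is $-1$, so $d_i>0$.
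\end{proof}

We fix these coordinates on one horoball from each orbit and transport them by $\Gamma$. Since $\Gamma_P\subset H$, the function $\tau$ and all metrics of the form \eqref{eq:ansatz} are well defined on every $B_P$. A lattice in $N$ meets $C$ in a lattice, so
\[
\Gamma_P\cap C=\langle z_P\rangle,\qquad z_P=\exp(\ell_PZ),\quad \ell_P>0.
\]
The numbers $\ell_P$ take finitely many values.

\subsection{The Einstein operator}
We identify symmetric $2$-tensors with symmetric endomorphisms and write $R(v,w)=[\nabla_v,\nabla_w]-\nabla_{[v,w]}$. If $h$ has orthonormal eigenvectors $v_i$ and eigenvalues $h_i$, the symmetric operator $\Ro$ satisfies $\scp{\Ro h,h}=\sum_{i\neq j}\sec(v_i,v_j)h_ih_j$. The \emph{Einstein operator} and its quadratic form are
\[
L=\nabla^*\nabla-2\Ro,\qquad \cQ(h)=\int|\nabla h|^2-2\scp{\Ro h,h}.
\]
For compactly supported $h$, integration by parts gives Koiso's formula \cite{Ko}, \cite[Section 12.H]{Be}:
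\[
\int\tfrac12\sum(\nabla_ih_{jk}-\nabla_jh_{ik})^2+|\mathrm{div}\,h|^2=\int|\nabla h|^2+\tr(\Ric\,h^2)-\scp{\Ro h,h}.
\]
In particular,
\begin{equation}\label{eq:koiso}
\cQ(h)\geq\int-\tr(\Ric\,h^2)-\scp{\Ro h,h}.
\end{equation}

For skew-symmetric endomorphisms $\xi_a$, the notation $R=\sum c_a\,\xi_a\otimes\xi_a$ means $R(v,w)=\sum c_a\scp{\xi_av,w}\xi_a$. Then $\sec(v,w)=-\sum c_a\scp{\xi_av,w}^2$ for orthonormal $v,w$. Put $T_\xi(h)=\tr(\xi h\xi h)$. Computing in an eigenbasis of $h$ shows that
\begin{gather}
\Ric=\sum c_a\xi_a^2,\qquad\scp{\Ro h,h}=\sum c_aT_{\xi_a}(h),\label{eq:RicT}\\
|[\xi,h]|^2=2|\xi h|^2+2T_\xi(h).\label{eq:comm}
\end{gather}

\section{Closing up the one-dimensional extension}

In this section we deform $g_0$ within the family \eqref{eq:ansatz}, see Proposition \ref{prop:curv}, and show that the deformed metric closes up smoothly when the center is made periodic, see Proposition \ref{prop:smooth}.

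\begin{definition}
For $\tau_0\geq0$, the \emph{model metric} on $(\tau_0,\infty)\times H$ is $g_\varphi$ with
\[
\varphi=\tfrac23\tau^2(1-m),\qquad m=(\tau_0/\tau)^3 .
\]
\end{definition}

Thus $0\leq m<1$, and $\tau_0=0$ gives $g_0$.

\subsection{Curvature}
Let $dr=d\tau/\sqrt\varphi$, let a prime denote $d/dr$, and put $\kappa=1/\sqrt2$. We use the orthonormal frame
\[
e_0=\partial_r,\quad e_1=\kappa U,\quad e_2=X/\sqrt\tau,\quad e_3=Y/\sqrt\tau,\quad e_4=Z/\sqrt\varphi .
\]
With $\alpha=\sqrt\varphi/(2\tau)$ and $\beta=\varphi_\tau/(2\sqrt\varphi)$, the nonzero brackets are
\begin{gather*}
[e_0,e_2]=-\alpha e_2,\quad[e_0,e_3]=-\alpha e_3,\quad[e_0,e_4]=-\beta e_4,\\
[e_1,e_2]=\kappa e_2,\quad[e_1,e_3]=-\kappa e_3,\quad[e_2,e_3]=2\alpha e_4 .
\end{gather*}
Since $m'=-6\alpha m$ and $\beta'+\beta^2=\frac12\varphi_{\tau\tau}$, we have
\begin{equation}\label{eq:ab}
\alpha^2=\frac{1-m}6,\qquad\alpha\beta=\frac{2+m}6,\qquad\alpha'=\frac m2,\qquad\beta'+\beta^2=\frac{2(1-m)}3 .
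\end{equation}

Let $E_{ij}$ be the skew-symmetric map that sends $e_i$ to $e_j$, sends $e_j$ to $-e_i$, and kills the other $e_k$. For distinct $i,j,k$ we have $[E_{ij},E_{jk}]=-E_{ik}$. Set
\[
\sigma_1=E_{04}+E_{23},\quad\sigma_2=E_{02}+E_{34},\quad\sigma_3=E_{03}-E_{24},\quad J=E_{04}-E_{23}.
\]
On $e_1^\perp$ these are complex structures, and the three $\sigma_a$ anticommute. The Levi-Civita connection is $\nabla_{e_i}e_j=\omega_ie_j$, where $\omega_0=\omega_1=0$ and
\begin{equation}\label{eq:omega}
\omega_2=\alpha\sigma_2-\kappa E_{12},\qquad\omega_3=\alpha\sigma_3+\kappa E_{13},\qquad\omega_4=\beta E_{04}-\alpha E_{23}.
\end{equation}
Indeed, these maps are skew-symmetric and $\omega_ie_j-\omega_je_i=[e_i,e_j]$. Let $\Pi_1$, $\Pi'$, $\Pi''$ be the orthogonal projections onto the spans of $e_1$, of $e_0,e_4$, and of $e_2,e_3$, and let $\Pi=\Pi'+\Pi''$. The mixed terms in $\omega_2^2$ and $\omega_3^2$ cancel, so
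\begin{equation}\label{eq:W}
W:=-\omega_2^2-\omega_3^2=\Pi_1+\frac{1-m}3\,\Pi+\frac12\,\Pi''.
\end{equation}

\begin{prop}\label{prop:curv}
The curvature tensor of the model metric is
\begin{equation}\label{eq:R}
\begin{split}
R={}&\omega_2\otimes\omega_2+\omega_3\otimes\omega_3+\frac m2(\sigma_2\otimes\sigma_2+\sigma_3\otimes\sigma_3)\\
&+\frac12J\otimes J+\frac{1-4m}6\,\sigma_1\otimes\sigma_1-\frac12E_{23}\otimes E_{23}.
\end{split}
\end{equation}
In particular the model metric is Einstein, with $\Ric=-I$.
\end{prop}

\begin{proof}
We have $R(e_i,e_j)=e_i(\omega_j)-e_j(\omega_i)+[\omega_i,\omega_j]-\omega_{[e_i,e_j]}$. This gives $R(e_0,e_1)=R(e_1,e_4)=0$ and
\begin{align*}
R(e_1,e_2)&=-\kappa\omega_2, & R(e_1,e_3)&=\kappa\omega_3,\\
R(e_0,e_2)&=\alpha\omega_2+\alpha'\sigma_2, & R(e_0,e_3)&=\alpha\omega_3+\alpha'\sigma_3,
\end{align*}
as well as
\begin{align*}
R(e_3,e_4)&=[\omega_3,\omega_4]=\alpha\omega_2+(\alpha\beta-2\alpha^2)\sigma_2,\\
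R(e_2,e_4)&=[\omega_2,\omega_4]=-\alpha\omega_3-(\alpha\beta-2\alpha^2)\sigma_3,\\
R(e_0,e_4)&=(\beta'+\beta^2)E_{04}-(\alpha'+\alpha\beta)E_{23},\\
R(e_2,e_3)&=[\omega_2,\omega_3]-2\alpha\omega_4=-2(\alpha\beta-\alpha^2)E_{04}+(4\alpha^2-\tfrac12)E_{23}.
\end{align*}
By \eqref{eq:ab},
\[
\alpha'=\alpha\beta-2\alpha^2=\tfrac m2,\quad\beta'+\beta^2=4\alpha^2=\tfrac{2(1-m)}3,\quad\alpha'+\alpha\beta=2(\alpha\beta-\alpha^2)=\tfrac{1+2m}3 .
\]
With these values the ten expressions agree with \eqref{eq:R}. Finally, \eqref{eq:RicT} and \eqref{eq:W} give
\[
\Ric=-W-\Big(m+\frac12+\frac{1-4m}6\Big)\Pi+\frac12\Pi''=-\Pi_1-\Pi=-I.\qedhere
\]
\end{proof}

\begin{lem}\label{lem:sym}
On $\X$ we have $\scp{\Ro h,h}\leq\frac23|h|^2$.
\end{lem}

\begin{proof}
When $m=0$ we have $\beta=2\alpha=2/\sqrt6$, and the second line of \eqref{eq:R} equals $\omega_4\otimes\omega_4$. So $R=\sum\omega_i\otimes\omega_i$, and \eqref{eq:RicT} and \eqref{eq:comm} give
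\[
\scp{\Ro h,h}=\tfrac12\sum|[\omega_i,h]|^2-|h|^2 .
\]
The formulas in the previous proof show that $\omega_2/\alpha$, $\omega_3/\alpha$, $\omega_4/\alpha$ satisfy the standard relations of $\mathfrak{so}(3)$. On symmetric matrices the eigenvalues of $\omega_4/\alpha=2E_{04}-E_{23}$ have modulus at most $4$. Hence each irreducible summand has highest weight $j\leq4$ and Casimir constant $j(j+1)\leq20$. Thus $\sum|[\omega_i,h]|^2\leq\frac{20}6|h|^2$.
\end{proof}

\subsection{The plane bundle}
Let $\Delta\subset H$ be a cocompact lattice that meets $N$ in a lattice, and let $\exp(\ell Z)$, $\ell>0$, generate $\Delta\cap C$. Then $\Delta\backslash H$ is a principal circle bundle over $\Sigma=\Delta C\backslash H$, and $\Sigma$ is a $2$-torus bundle over a circle. Collapsing the circles over $\tau_0$ in $[\tau_0,\infty)\times\Delta\backslash H$ produces the associated plane bundle over $\Sigma$. We call its zero section the \emph{core}.

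\begin{prop}\label{prop:smooth}
If $\tau_0=2\pi/\ell$, the model metric extends smoothly to this plane bundle. Its curvature tensor and each covariant derivative of it are bounded independently of $\Delta$.
\end{prop}

\begin{proof}
Normalize $r=0$ at $\tau_0$. Then $\tau(r)$ solves $\tau''=\frac12\varphi_\tau(\tau)$ with $\tau'(0)=0$, so it is a smooth even function. Hence $\sqrt\varphi=\tau'$ is smooth and odd, with derivative $\frac12\varphi_\tau(\tau_0)=\tau_0$ at $0$. The forms $\theta_U,\theta_X,\theta_Y$ descend to $\Sigma$, and $\tau_0\theta_Z$ is a connection form of period $2\pi$. So the metric is smooth across the core.

The automorphism $(U,X,Y,Z)\mapsto(U,cX,cY,c^2Z)$, together with $\tau\mapsto\tau/c^2$, identifies the model metrics for different $\tau_0>0$ and preserves $m$. So it suffices to bound the curvature for one value of $\tau_0$. The region $m\geq\frac12$ is compact. Where $m\leq\frac12$, the functions $\alpha,\beta,m$ and all their $r$-derivatives are bounded, so the bounds follow from \eqref{eq:omega} and \eqref{eq:R}.
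\end{proof}

\section{The Einstein operator on the model}

Near the core $\Ro$ has eigenvalues larger than $1$, so \eqref{eq:koiso} does not make $\cQ$ positive. We first treat tensors that are constant along $N$, and then show that the remaining ones have large energy when the $N$-orbits are small. Throughout, a symmetric tensor is identified with its matrix in the frame $e_0,\dots,e_4$, so that $\nabla_{e_i}h=e_i(h)+[\omega_i,h]$.

\subsection{A pointwise inequality}

\begin{lem}\label{lem:pointwise}
For every symmetric matrix $h$,
\[
q(h):=\sum_{i=2}^4|[\omega_i,h]|^2-2\scp{\Ro h,h}\geq(2-4m)|h|^2 .
\]
\end{lem}

\begin{proof}
Let $\hat h=\Pi h\Pi$. For a unit vector $v\perp e_1$, the vectors $v,\sigma_1v,\sigma_2v,\sigma_3v$ form an orthonormal basis of $e_1^\perp$. It follows that $\sum_a\sigma_ah\sigma_a=\hat h-(\tr\hat h)\Pi$, and so $\sum_aT_{\sigma_a}(h)=|\hat h|^2-(\tr\hat h)^2$. We insert \eqref{eq:R} in \eqref{eq:RicT} and apply \eqref{eq:comm} to $\omega_2$ and $\omega_3$. The result is
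\begin{equation}\label{eq:q}
\begin{split}
q(h)={}&2\tr(Wh^2)+|[\omega_4,h]|^2-m\big(|\hat h|^2-(\tr\hat h)^2\big)\\
&-T_J(h)-\frac{1-7m}3\,T_{\sigma_1}(h)+T_{E_{23}}(h).
\end{split}
\end{equation}
Each term is invariant under the torus generated by $E_{04}$ and $E_{23}$. Under this torus the symmetric matrices split into the fixed space, spanned by $\Pi_1,\Pi',\Pi''$, and six inequivalent planes, of weights $(1,0)$, $(0,1)$, $(2,0)$, $(0,2)$, $(1,1)$ and $(1,-1)$. The splitting is orthogonal for $q$, so we can check each summand separately.

For $h=x\Pi_1+y\Pi'+z\Pi''$ we have $T_J=T_{\sigma_1}=-2(y^2+z^2)$ and $T_{E_{23}}=-2z^2$. Then \eqref{eq:q} becomes
\[
q(h)=2x^2+(4-8m)(y^2+z^2)+4m(y+z)^2=2|h|^2-4m(y-z)^2 .
\]
Since $(y-z)^2\leq|h|^2$, the inequality holds here.

On the plane of weight $(j,k)$ we have $\tr\hat h=0$, and $|[\xi,h]|=|js+kt|\,|h|$ for $\xi=sE_{04}+tE_{23}$. The values of $T_\xi$ then follow from \eqref{eq:comm}. For $|h|=1$ we obtain:
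\[
\renewcommand{\arraystretch}{1.35}
\begin{array}{c|cccccc|c}
\text{weight}&2\tr(Wh^2)&|[\omega_4,h]|^2&|\hat h|^2&T_J&T_{\sigma_1}&T_{E_{23}}&q(h)\\ \hline
(1,0)&\frac{4-m}3&\beta^2&0&0&0&0&\frac{4-m}3+\beta^2\\
(0,1)&\frac{11-2m}6&\alpha^2&0&0&0&0&2-\frac m2\\
(2,0)&\frac{2-2m}3&4\beta^2&1&1&1&0&4\beta^2-\frac{2-2m}3\\
(0,2)&\frac{5-2m}3&4\alpha^2&1&1&1&1&2\\
(1,1)&\frac{7-4m}6&(\beta-\alpha)^2&1&-1&1&0&\frac{11+4m}6+(\beta-\alpha)^2\\
(1,-1)&\frac{7-4m}6&(\beta+\alpha)^2&1&1&-1&0&\frac12-4m+(\beta+\alpha)^2
\end{array}
\]
By \eqref{eq:ab} we have $\alpha\leq1/\sqrt6$, $\beta\geq2/\sqrt6$ and $\beta+\alpha=1/(2\alpha)\geq3/\sqrt6$. So every entry of the last column is at least $2-4m$.
\end{proof}

\subsection{Tensors on a quotient}
In the next statement $\tau_0$ is not tied to $\Delta$. The volume form on $(\tau_0,\infty)\times\Delta\backslash H$ is $\sqrt2\,\tau\,d\tau\,d\mu$, where $\mu$ is a Haar measure.

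\begin{prop}\label{prop:modelgap}
Let $\Delta\subset H$ be a cocompact lattice that meets $N$ in a lattice. There is $\tau_*>0$, depending only on $\Delta$, with the following property. If $0<\tau_0<\tau_*$ and $h$ is a smooth bounded symmetric tensor on $(\tau_0,\infty)\times\Delta\backslash H$ that vanishes for $\tau\geq\tau_*$ and has $\int|\nabla h|^2<\infty$, then for the model metric
\[
\cQ(h)\geq2\int|h|^2 .
\]
\end{prop}

\begin{proof}
The group $H$ acts unitarily on $L^2(\Delta\backslash H)$ by right translations, and the orbits of the normal subgroups $C\subset N$ are compact. Hence $L^2(\Delta\backslash H)$ is the orthogonal sum of three invariant subspaces: the $N$-invariant functions, the $C$-invariant functions with mean zero on each $N$-orbit, and the functions with mean zero on each $C$-orbit. Split the entries of $h$ accordingly, $h=h^0+h^1+h^2$. The projections are given by averaging, so each $h^j$ is smooth and bounded. They commute with the $e_i$, and the matrices $\omega_i$ and $\Ro$ depend only on $\tau$. Thus both $\cQ$ and $\int|h|^2$ split as sums, and we may treat the three pieces separately.

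\smallskip
\textsc{Case I}: $h=h^0$. Here $e_i(h)=0$ for $i=2,3,4$, so Lemma \ref{lem:pointwise} gives
\[
|\nabla h|^2-2\scp{\Ro h,h}\geq\varphi|\partial_\tau h|^2+(2-4m)|h|^2 .
\]
We have $\varphi(\tau_0)=0$ and $2\varphi_\tau-4\varphi/\tau=4m\tau$. Expanding the square and integrating by parts,
\[
0\leq\int_{\tau_0}^\infty\Big|\partial_\tau h+\frac{2h}\tau\Big|^2\varphi\,\tau\,d\tau=\int_{\tau_0}^\infty\big(\varphi|\partial_\tau h|^2-4m|h|^2\big)\,\tau\,d\tau .
\]
Together these inequalities prove the claim in this case.

\smallskip
\textsc{Case II}: $h=h^1$. The $N$-orbits in $\Delta C\backslash H$ form a compact family of $2$-tori, which are flat for the metric making $X,Y$ orthonormal. So there is $c=c(\Delta)>0$ such that on each level set of $\tau$
\[
\int\big(|e_2(h)|^2+|e_3(h)|^2\big)d\mu\geq\frac c\tau\int|h|^2d\mu .
\]
We have $|\nabla_{e_i}h|^2\geq\frac12|e_i(h)|^2-|[\omega_i,h]|^2$, and $\omega_2$, $\omega_3$, $\Ro$ are bounded by absolute constants. The claim follows when $\tau_*$ is small.

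\smallskip
\textsc{Case III}: $h=h^2$. Let $\exp(\ell Z)$ generate $\Delta\cap C$. On each level set, $\|Z(h)\|\geq\frac{2\pi}\ell\|h\|$ in $L^2(\mu)$. Since $\sqrt\varphi\,\alpha\leq\tau/3$ and $\sqrt\varphi\,\beta\leq\tau$, we have $|[\sqrt\varphi\,\omega_4,h]|\leq3\tau|h|$. Therefore
\[
\|\nabla_{e_4}h\|\geq\frac1{\sqrt\varphi}\Big(\frac{2\pi}\ell-3\tau\Big)\|h\| .
\]
As $\sqrt\varphi\leq\tau$ and $\Ro$ is bounded, the claim again follows when $\tau_*$ is small.
\end{proof}

\section{The closed manifolds}

We now define $M_p$ and determine the part of its topology that we need, see Proposition \ref{prop:top}. We then glue the model metric to $g_0$ and prove a uniform spectral gap, see Proposition \ref{prop:gap}. From here on $p$ is a large prime, and $c$ and $A$ denote positive constants that do not depend on $p$.

\subsection{Topology}
Let $\Lambda_p\subset\Gamma$ be the subgroup generated by the elements $z_P^p$, for all $P$. It is normal and infinite. By the theorem of Margulis \cite[Chapter IV]{Ma}, \cite[Section 17.1]{Mo}, every infinite normal subgroup of a lattice in $\SL_3(\R)$ has finite index. So $\Phi=\Gamma/\Lambda_p$ is a finite group.

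As an element of $\Gamma$, $z_P=I+S_P$, where $S_P\neq0$ has entries in $\Z[\sqrt2]$ and $S_P^2=0$. Thus $z_P^k=I+kS_P$, and every element of $\Lambda_p$ is congruent to $I$ modulo $p$. The $S_P$ fall into finitely many $\Gamma$-conjugacy classes, so for large $p$ none of them is divisible by $p$. It follows that, in the coordinates of $B_P$,
\[
\Lambda_p\cap C=\langle z_P^p\rangle .
\]
Put $\tau_P=2\pi/(p\ell_P)$. Then $c/p\leq\tau_P\leq A/p<\tau_1/2$.

\begin{definition}
Remove from each horoball $B_P$ the subset $\{\tau<\tau_P\}$, and divide what remains of $\X$ by $\Lambda_p$. The closed manifold $M_p$ is obtained by collapsing the $C$-orbits in each boundary component.
\end{definition}

Equivalently, each cusp of $\Lambda_p\backslash\X$ is replaced by a disc bundle as in Proposition \ref{prop:smooth}, with $\Delta=\Lambda_p\cap\Gamma_P$ and $\tau_0=\tau_P$. The group $\Phi$ acts on $M_p$, freely away from the cores.

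\begin{prop}\label{prop:top}
The manifold $M_p$ is simply connected, and $b_2(M_p)\to\infty$ as $p\to\infty$.
\end{prop}

\begin{proof}
By van Kampen's theorem, $\pi_1(M_p)$ is the quotient of $\Lambda_p$ by the subgroup generated by all $z_P^p$. This quotient is trivial by the definition of $\Lambda_p$.

Let $\Sigma_1,\dots,\Sigma_k$ be the cores, which are disjoint closed orientable three-manifolds, and let $T_i\subset\Sigma_i$ be a torus fiber. The normal circle bundle of $\Sigma_i$, restricted to $T_i$, is a compact quotient of $N$. Its fundamental group is not abelian, so its Euler number is nonzero. Up to sign this number is the intersection number $\Sigma_i\cdot T_i$, while $\Sigma_i\cdot T_j=0$ for $i\neq j$. Hence $b_2(M_p)\geq k$.

For a fixed $P$ we have $k\geq[\Gamma:\Lambda_p\Gamma_P]$. Suppose that this index is bounded along an infinite set of primes. As $\Gamma$ is finitely generated, a single finite index subgroup $\Gamma'$ equals $\Lambda_p\Gamma_P$ for infinitely many $p$. The third derived subgroup of $H$ is trivial, so that of $\Gamma'$ lies in $\Lambda_p$ for all these $p$, and is therefore trivial. This is impossible, since a lattice in $\SL_3(\R)$ is Zariski dense and so is not solvable.
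\end{proof}

\subsection{The approximate metric}
Fix a smooth function $\chi(\tau)$ with values in $[0,1]$, equal to $1$ for $\tau\leq\tau_1/2$ and to $0$ for $\tau\geq3\tau_1/4$. Let $\bar g$ be $g_0$ outside the horoballs, and in $B_P$ let it be $g_\varphi$ with
\[
\varphi=\tfrac23\tau^2\big(1-\chi(\tau)(\tau_P/\tau)^3\big).
\]
By Proposition \ref{prop:smooth}, $\bar g$ is a smooth $\Phi$-invariant metric on $M_p$. We call the regions $\{\tau<\tau_1/2\}$ the \emph{caps}, and their complement the \emph{thick part}. On the caps $\bar g$ is a model metric. The thick part covers a fixed compact subset of $\Gamma\backslash\X$, on which $\bar g-g_0=O(p^{-3})$ together with all derivatives. Consequently, for each $j$,
\begin{equation}\label{eq:approx}
|\nabla^jR|\leq A_j,\qquad|\nabla^j\mathcal E|\leq A_j\,p^{-3},\qquad\text{where }\mathcal E=\Ric(\bar g)+\bar g .
\end{equation}

Let $O=M_p/\Phi$. Its volume lies between $c$ and $A$. For $\Phi$-invariant tensors we take all integrals over $O$; that is, integrals over $M_p$ are divided by $|\Phi|$. We write $\|\cdot\|$ for the resulting $L^2$ norm.

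\begin{prop}\label{prop:gap}
For large $p$, every smooth $\Phi$-invariant symmetric tensor $h$ on $(M_p,\bar g)$ satisfies $\cQ(h)\geq\frac14\|h\|^2$.
\end{prop}

\begin{proof}
On the caps $|\nabla\log\tau|^2=\varphi/\tau^2\leq\frac23$. So there are smooth $\Phi$-invariant functions $\eta_1,\eta_2$ with $\eta_1^2+\eta_2^2=1$ and $|\nabla\eta_i|\leq A/\log p$, such that $\eta_1$ is supported in $\{\tau<p^{-1/3}\}$ and equals $1$ on $\{\tau\leq p^{-2/3}\}$. Then
\[
\cQ(h)=\cQ(\eta_1h)+\cQ(\eta_2h)-\int\big(|\nabla\eta_1|^2+|\nabla\eta_2|^2\big)|h|^2 .
\]
On each cap, $\eta_1h$ descends to a tensor on $(\tau_P,\infty)\times\Gamma_P\backslash H$. The lattices $\Gamma_P$ are finite in number and do not depend on $p$. So Proposition \ref{prop:modelgap}, applied with $\Delta=\Gamma_P$, gives $\cQ(\eta_1h)\geq2\|\eta_1h\|^2$ for large $p$.

The support of $\eta_2$ consists of the thick part and of points of the caps where $m\leq A/p$. By \eqref{eq:R} and Lemma \ref{lem:sym}, on this set $\Ro\leq\frac23+o(1)$ and $\Ric=-I+o(1)$, uniformly as $p\to\infty$. Now \eqref{eq:koiso} gives $\cQ(\eta_2h)\geq(\frac13-o(1))\|\eta_2h\|^2$. Adding the estimates proves the proposition.
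\end{proof}

\section{Einstein metrics on the closed manifolds}

The orbifolds $O$ collapse near the cores as $p\to\infty$. We show that this costs a factor $p$ in the linear estimate, see Lemma \ref{lem:linear}. The error in \eqref{eq:approx} is of order $p^{-3}$, so it absorbs this loss.

\subsection{The linear estimate}

\begin{lem}\label{lem:average}
There is $R_0$, independent of $p$, such that for every $x\in M_p$ and every continuous $\Phi$-invariant tensor $h$,
\[
\frac1{\vol B_{R_0}(x)}\int_{B_{R_0}(x)}|h|^2\leq Ap^2\|h\|^2 .
\]
Here the ball and the integral on the left are taken in $M_p$.
\end{lem}

\begin{proof}
We claim that for a suitable $R_0$, every ball $B^O_{R_0}(y)$ in $O$ has volume at least $cp^{-2}$. The image of the thick part has bounded diameter and volume at least $c$, which handles the points $y$ in it. In a cap, the level sets of $\tau$ in $O$ have bounded diameter. If $\tau(y)=t$, the shell $\{t\leq\tau\leq2t\}$ has width $\int_t^{2t}d\tau/\sqrt\varphi\leq A$, and it has volume at least $ct^2\geq cp^{-2}$. This proves the claim.

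For $y\in O$ off the cores, let $n(y)$ be the number of its preimages in $B_{R_0}(x)$. Since $\Phi$ acts by isometries, almost every point of $B^O_{R_0}(y)$ has at least $n(y)$ preimages in $B_{2R_0}(x)$. With the Bishop--Gromov inequality this gives
\[
cp^{-2}\,n(y)\leq\vol B_{2R_0}(x)\leq A\vol B_{R_0}(x).
\]
The lemma follows, because $\int_{B_{R_0}(x)}|h|^2=\int_On\,|h|^2$.
\end{proof}

By \eqref{eq:approx} there is a fixed radius on which every exponential map of $\bar g$ is a local diffeomorphism, and pulls $\bar g$ back to a metric with uniform bounds on all derivatives. We define H\"older norms by pulling back to these balls and taking the supremum over the base point. The interior Schauder estimates then hold with constants independent of $p$. For $\Phi$-invariant tensors set
\begin{align*}
\|f\|_{(0)}&=\|f\|_{C^{0,1/2}}+p\|f\|,\\
\|h\|_{(2)}&=\|h\|_{C^{2,1/2}}+p\big(\|h\|+\|\nabla h\|+\|\nabla^2h\|\big).
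\end{align*}

\begin{lem}\label{lem:linear}
For large $p$, the operator $L$ of $\bar g$ is an isomorphism from $\Phi$-invariant symmetric tensors of class $C^{2,1/2}$ to those of class $C^{0,1/2}$, and
\[
\|h\|_{(2)}\leq A\|Lh\|_{(0)} .
\]
\end{lem}

\begin{proof}
The operator $L$ is elliptic and self-adjoint, and it commutes with $\Phi$. By Proposition \ref{prop:gap} it is positive on invariant tensors, so it is an isomorphism. Let $Lh=f$. The same proposition gives $\|h\|\leq4\|f\|$, and then $\|\nabla h\|^2\leq\cQ(h)+A\|h\|^2\leq A\|f\|^2$. Integrating by parts and commuting derivatives, \eqref{eq:approx} gives
\[
\|\nabla^2h\|\leq A\big(\|\nabla^*\nabla h\|+\|\nabla h\|+\|h\|\big)\leq A\|f\| .
\]

By Kato's inequality, $u=|h|+\sup|f|$ satisfies $-\nabla^*\nabla u\geq-Au$ weakly. On a complete manifold with Ricci curvature bounded below, a nonnegative function with this property obeys the mean value inequality
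\[
u(x)^2\leq\frac A{\vol B_{R_0}(x)}\int_{B_{R_0}(x)}u^2 ,
\]
with no assumption on the injectivity radius, see \cite{SC}. With Lemma \ref{lem:average} this yields $\sup|h|\leq A(p\|f\|+\sup|f|)$. The Schauder estimate $\|h\|_{C^{2,1/2}}\leq A(\|f\|_{C^{0,1/2}}+\sup|h|)$ finishes the proof.
\end{proof}

\subsection{The nonlinear equation}
For a metric $g$, let $\delta_g=-\mathrm{div}_g$, let $\delta_g^*$ be the symmetrized covariant derivative on $1$-forms, and let $\mathcal B_g=\delta_g+\frac12d\tr_g$ be the Bianchi operator.

\begin{prop}\label{prop:solve}
For large $p$ there is a smooth $\Phi$-invariant tensor $h$ with $\|h\|_{(2)}\leq Ap^{-2}$ such that $g=\bar g+h$ satisfies $\Ric(g)=-g$.
\end{prop}

\begin{proof}
Consider the equation
\[
\Psi(h):=\Ric(g)+g+\delta_g^*\mathcal B_{\bar g}(h)=0,\qquad g=\bar g+h .
\]
The formula for the variation of the Ricci tensor \cite[Theorem 1.174]{Be} gives
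\[
\Psi(h)=\mathcal E+\tfrac12Lh+\tfrac12(\mathcal Eh+h\mathcal E)+\mathcal N(h).
\]
Here $\mathcal N(h)$ is a smooth function of $h,\nabla h,\nabla^2h$ and the curvature of $\bar g$ that vanishes to second order at $h=0$. For $h_1,h_2$ small in $C^{2,1/2}$ it satisfies the pointwise bound
\[
|\mathcal N(h_1)-\mathcal N(h_2)|\leq A\big(\|h_1\|_{C^2}+\|h_2\|_{C^2}\big)\sum_{j=0}^2|\nabla^j(h_1-h_2)|,
\]
and the corresponding bound in H\"older norms. Hence
\[
\|\mathcal N(h_1)-\mathcal N(h_2)\|_{(0)}\leq A\big(\|h_1\|_{(2)}+\|h_2\|_{(2)}\big)\|h_1-h_2\|_{(2)} .
\]
By \eqref{eq:approx} and the bound on $\vol O$ we also have
\[
\|\mathcal E\|_{(0)}\leq Ap^{-2},\qquad\|\mathcal Eh+h\mathcal E\|_{(0)}\leq Ap^{-3}\|h\|_{(2)} .
\]
Lemma \ref{lem:linear} now shows that, for a suitable constant $A'$ and large $p$, the map
\[
h\longmapsto-L^{-1}\big(2\mathcal E+\mathcal Eh+h\mathcal E+2\mathcal N(h)\big)
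\]
is a contraction of the ball $\|h\|_{(2)}\leq A'p^{-2}$ of $\Phi$-invariant tensors. Its fixed point solves $\Psi(h)=0$. This system is elliptic for small $h$, so $h$ is smooth.

Let $\zeta=\mathcal B_{\bar g}(h)$. The operator $\mathcal B_g$ annihilates $\Ric(g)$ and $g$, so applying it to $\Psi(h)=0$ gives
\[
0=2\mathcal B_g\delta_g^*\zeta=\nabla^*\nabla\zeta-\Ric(\zeta),
\]
where the right side is computed with $g$. Since $g$ is $C^2$-close to $\bar g$, its Ricci tensor is negative definite. Pairing with $\zeta$ and integrating over $M_p$ shows that $\zeta=0$. Thus $\Ric(g)=-g$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorems \ref{thm:precise} and \ref{thm:main}]
Let $g_p$ be the metric of Proposition \ref{prop:solve}. Proposition \ref{prop:top} shows that $M_p$ is simply connected and gives (3), and hence Theorem \ref{thm:main}. Part (2) follows from \eqref{eq:approx} and the bound on $h$.

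If the holonomy were reducible, $M_p$ would have a closed simply connected de Rham factor of dimension at most two with negative Ricci curvature, which is impossible. Nor is $M_p$ symmetric, since simply connected symmetric spaces with $\Ric<0$ are non-compact. Berger's classification \cite[Chapter 10]{Be} gives (1).

For (4), note that the regions $\{\tau<t\}$ occupy a proportion at most $At^2$ of the volume. Fix $t$. The complement of these regions lies over a fixed compact subset of $\Gamma\backslash\X$, and on its $R$-neighborhood $g_p-g_0\to0$ in $C^2$. Only finitely many elements of $\Gamma$ move some point of a given compact subset of $\X$ by at most $2R$. For large $p$, the identity is the only one of them congruent to $I$ modulo $p$. Since $\Lambda_p$ is normal, the $R$-balls of $\X$ centered over the complement embed in $M_p$. Letting $t\to0$ proves (4).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dim}]
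For $k\geq2$, a smooth hypersurface of degree at least $k+3$ in $\mathbb{CP}^{k+1}$ is simply connected and has a K\"ahler metric with $\Ric=-g$ \cite{Au,Ya}. This covers the even dimensions $n\geq4$. Theorem \ref{thm:main} covers $n=5$, and the products of these hypersurfaces with $M_p$ cover the odd dimensions $n\geq9$.
\end{proof}

\end{document}
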